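\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{lmm}{Lemma}
\newtheorem{prp}{Proposition}

\begin{document}
\title{The unrooted stable tree:\\ crossings, conformal invariance,\\
and a Cardy formula in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We embed the stable tree of index $\alpha\in(1,2]$ in $\R^d$ by Brownian
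motion and forget its root. The measure of the trees that meet given
disjoint compact sets is computed exactly, in terms of maximal solutions of
$\Delta u=u^\alpha$. For $\alpha=(d+2)/(d-2)$ the unrooted tree is
conformally invariant, and the formula becomes an alternating sum of
renormalized volumes of Loewner--Nirenberg metrics. We apply this to
critical percolation on $\Z^D$, $D\geq 11$. The number of spanning clusters
of a cube, studied by Aizenman, obeys a law of large numbers whose limit is
given by our formula. The projections of the clusters on six coordinates
have a conformally invariant Poisson limit, with explicit crossing
probabilities.
\end{abstract}

\bigskip
\noindent{\bf A.M.S. Classification.} 60J80, 60K35, 35J61, 53C18.

\section{Introduction}

Continuum random trees describe large critical structures in high
dimension, much as conformally invariant curves do in the plane. The stable
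trees of Duquesne and Le Gall \cite{DLG} stand out among them for two
reasons. Miermont \cite{Mi} showed that, when split at a given height, they
break into rescaled copies of themselves, and he identified the resulting
self-similar fragmentation. Haas, Pitman and Winkel \cite{HPW} then showed
that they are the only fragmentation trees whose law is unchanged by moving
the root to a random leaf. Our aim is to draw from these two properties
what the planar theory owes to Cardy \cite{Ca} and Smirnov \cite{Sm}: an
exact formula for crossings, a conformal symmetry, and the proof that
critical percolation obeys both.

We first describe the objects informally; details are in
Sect.~\ref{prelim}. Fix $\alpha\in(1,2]$ and $d\geq1$. Let $\N_x$ be the
excursion measure of the stable tree with branching mechanism
$\lambda^\alpha$, mapped into $\R^d$ by running Brownian motion with
generator $\Delta$ along its branches, the root being sent to $x$. Let
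$\mu$ be the image of the mass measure, $\zeta$ its total mass, and $\RR$
its support, which is the range of the tree. For $\alpha=2$ and $\zeta=1$,
$\mu$ is Aldous' integrated super-Brownian excursion \cite{Al}, up to scale.
We remove the root as Lawler and Werner \cite{LW} do for Brownian loops, by
setting
$$\M(F)=\int_{\R^d}\dd x\;\N_x\big(F(\mu)/\zeta\big).$$
The {\em crossing mass} of non-empty compact sets $K_1,\ldots,K_n$ is
$$\Lambda(K_1,\ldots,K_n)=\M(\RR\cap K_i\neq\emptyset
\mbox{ for every }i).$$
For $K$ compact, let $u_K$ be the maximal nonnegative solution of
$\Delta u=u^\alpha$ in $\R^d\setminus K$, {\em extended by $0$ on $K$}. For
$I\subset\{1,\ldots,n\}$ write $K_I=\bigcup_{i\in I}K_i$.

\begin{thm}\label{T1}
Let $n\geq2$ and let $K_1,\ldots,K_n\subset\R^d$ be pairwise disjoint
compact sets. Their crossing mass is finite, and
\begin{equation}\label{main}
\Lambda(K_1,\ldots,K_n)=\kappa_\alpha\int_{\R^d}
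\sum_{I\neq\emptyset}(-1)^{|I|}\,u_{K_I}(x)^{\alpha+1}\,\dd x,
\qquad \kappa_\alpha=\frac{\alpha-1}{2(\alpha+1)},
\end{equation}
the integral being absolutely convergent.
\end{thm}

No regularity is required of the sets. The separate terms in (\ref{main})
usually have infinite integrals, and for one value of $\alpha$ these are
volumes. Suppose that $\alpha=(d+2)/(d-2)$, which forces $d\geq6$, and that
$K$ is {\em smooth}, that is, the closure of a bounded open set with smooth
boundary. By Loewner and Nirenberg \cite{LN},
$$g_K=\frac{4}{d(d-2)}\,u_K^{4/(d-2)}\,|\dd x|^2$$
is the unique complete conformal metric of scalar curvature $-d(d-1)$ on
$(\R^d\cup\{\infty\})\setminus K$. Graham \cite{Gr} and Gover and Waldron
\cite{GW} proved the expansion
\begin{equation}\label{renvol}
{\rm Vol}_{g_K}\{\dist(\cdot,K)>\eps\}=\sum_{j=1}^{d-1}c_j\eps^{-j}
+c_0\log\frac1\eps+V(K)+o(1),\qquad\eps\downarrow0,
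\end{equation}
whose constant term $V(K)$ is called the {\em renormalized volume}.

\begin{thm}\label{T2}
The distribution of $\RR$ under $\M$ is invariant under all M\"obius
transformations if and only if $\alpha=(d+2)/(d-2)$. In this case, for
$n\geq2$ pairwise disjoint smooth sets,
\begin{equation}\label{volform}
\Lambda(K_1,\ldots,K_n)=\frac1d\Big(\frac{d(d-2)}{4}\Big)^{d/2}
\sum_{I\neq\emptyset}(-1)^{|I|}\,V(K_I).
\end{equation}
\end{thm}

By Liouville's theorem, every conformal map between domains of $\R^d$,
$d\geq3$, is M\"obius. Thus each dimension $d\geq6$ has one stable tree
with the conformal restriction property of the planar Brownian loop
measure. It is the Brownian tree when $d=6$. Formula (\ref{volform}) also
has a purely geometric consequence: for $d\geq 6$ the alternating sum of
renormalized volumes is positive, and nondecreasing in each $K_i$.

We turn to critical nearest-neighbor bond percolation on $\Z^D$,
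$D\geq11$. Fix $1\leq d\leq D$, identify $\Z^d$ with
$\Z^d\times\{0\}\subset\Z^D$, and let $\pi$ be the projection on the first
$d$ coordinates. For an integer $L$, call $\pi(\CC)/L$ the {\em shadow} of
the cluster $\CC$. All clusters are finite; give each of them an
independent uniform root. Let
$$X_L=\#\{\mbox{clusters with root in $\Z^d$ whose shadow meets each of }
K_1,\ldots,K_n\}.$$
If $d=D$, this is just the number of clusters that meet every $LK_i$. If
$d<D$, its mean is the number of clusters meeting every cylinder
$LK_i\times\Z^{D-d}$, per site of $\Z^{D-d}$. Call a compact set $K$
{\em thick} if its interior has positive upper Lebesgue density at every
point of $K$. Smooth sets and boxes are thick.

\begin{thm}\label{T3}
For $D\geq11$ there is a constant $\theta=\theta(D)\in(0,\infty)$ with the
following properties. Let $K_1,\ldots,K_n\subset\R^d$ be thick compact
sets, two of which are disjoint, and let $\Lambda$ be their crossing mass
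for $\alpha=2$. As $L\to\infty$:
\begin{itemize}
\item[\rm(i)] $L^{6-d}E[X_L]\to\theta\Lambda$.
\item[\rm(ii)] If $d>6$, then $L^{6-d}X_L\to\theta\Lambda$ in mean. This
also holds for $d=D$ and the two faces
$A_\pm=\{\pm1\}\times[-1,1]^{D-1}$.
\item[\rm(iii)] If $d=6$, then $X_L$ converges in law to the number of trees
meeting every $K_i$ in a Poisson cloud with intensity $\theta\M$. The
convergence holds jointly for finitely many families of sets.
\end{itemize}
\end{thm}

Let us comment on these statements. The clusters that join $LA_-$ to
$LA_+$ are the incipient spanning clusters of Aizenman \cite{Ai}. He showed
that there are at least $o(1)L^{D-6}$ of them with high probability, and
Chatterjee, Hanson and Sosoe \cite{CHS} showed that their mean number is
$O(L^{D-6})$. To our knowledge, neither the existence of a limit nor its
value was known. By Theorems \ref{T1} and \ref{T3},
$$\frac{\#\{\mbox{spanning clusters}\}}{L^{D-6}}\longrightarrow
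\frac\theta6\int_{\R^D}\big(u_{A_-\cup A_+}^3-u_{A_-}^3-u_{A_+}^3\big)
\,\dd x .$$
The lattice enters only through $\theta$, which cancels from ratios of such
counts.

Next, (iii) and Theorem \ref{T2} say that {\em the six-dimensional shadows
of high-dimensional critical percolation have a conformally invariant
limit}. The corresponding Cardy formula is, for disjoint smooth sets
$K_1,K_2\subset\R^6$,
$$P(X_L\geq1)\longrightarrow
1-\exp\Big(-36\,\theta\,\big[V(K_1\cup K_2)-V(K_1)-V(K_2)\big]\Big).$$
For two spheres the right-hand side reduces to elliptic integrals, see
Sect.~\ref{explicit}.

Several ideas come from elsewhere. The link between branching and
$\Delta u=u^\alpha$ is Dynkin's \cite{Dy}. The covariance of the {\em
rooted} measures $\N_x$, used for Theorem \ref{T2}, is only a translation of
the classical covariance of this equation \cite{LN}. Physicists have long
used the facts that a classical action sums tree diagrams and that the
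cubic action is conformal in dimension six. Theorem \ref{T3} takes as input
the scaling limit of one rooted cluster, proved by Cabezas, Croydon,
Fribergh and Kawamoto \cite{CCFK} on the basis of \cite{CCHS}, and
independently, under lace expansion hypotheses, by Blanc-Renaudie and
Hutchcroft \cite{BH}. Evidence of M\"obius covariance for long-range
percolation is discussed in \cite{Hu}.

The paper is arranged as follows. Sect.~\ref{prelim} defines the trees and
collects what we need about the equation. Theorems \ref{T1} and \ref{T2}
are proved in Sect.~\ref{study}. Theorem \ref{T3} is proved in
Sect.~\ref{perco}, with the help of an estimate on thin clusters that is
established in Sect.~\ref{thin}, where the faces $A_\pm$ are also treated.

\section{Preliminaries}\label{prelim}

We write $K^r$ for the closed $r$-neighborhood of $K$, and $C$ for finite
constants that may change from line to line.

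\subsection{The stable tree, with and without a root}

Let $(H_s,0\leq s\leq\zeta)$ be the height process under the excursion
measure $N$ associated with the Laplace exponent $\lambda^\alpha$,
normalized by $N(1-e^{-\lambda\zeta})=\lambda^{1/\alpha}$; see
\cite{DLG,Mi}. It codes a real tree through the distance
$$d_H(s,t)=H_s+H_t-2\min_{[s\wedge t,s\vee t]}H.$$
Given $H$, let $(Z_s,0\leq s\leq \zeta)$ be a centered Gaussian process in
$\R^d$ with $Z_0=0$ and independent coordinates, each having increments of
variance $2d_H(s,t)$. Since $H$ is H\"older continuous, we may take $Z$
continuous. Under $\N_x$, $\mu$ is the image of Lebesgue measure on
$[0,\zeta]$ by $x+Z$, so that $\RR=x+Z([0,\zeta])$ is compact, connected,
and contains $x$. The image of an ancestral line is a Brownian path. Hence
$\Lambda>0$ for sets with non-empty interiors, and for $A_\pm$.

The measure $\M$ is translation invariant, and an $\M$-negligible event is
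$\N_x$-negligible for almost every $x$. The next lemma restores the root.
It also shows that $\M$ is $\sigma$-finite.

\begin{lmm}\label{palm}
For every measurable $F\geq0$,
$$\M\Big(\int\mu(\dd y)F(y,\mu)\Big)=\int\dd y\;\N_y(F(y,\mu)).$$
\end{lmm}

\begin{proof}
Write $\mu+x$ for the translate of $\mu$ by $x$. Re-rooting the height
process at a uniform time $s\in[0,\zeta]$ preserves $N$
\cite[Proposition 2.1]{DLG2}, and the Gaussian process attached to the
re-rooted tree is a cyclic shift of $Z-Z_s$. Hence
$\N_0(\zeta^{-1}\int_0^\zeta G(\mu-Z_s)\dd s)=\N_0(G(\mu))$ for
$G\geq0$. With the change of variables $y=x+Z_s$, the left-hand side of the
statement is
$$\N_0\Big(\frac1\zeta\int_0^\zeta\!\dd s\int\!\dd x\,F(x+Z_s,\mu+x)\Big)
=\int\!\dd y\;\N_0\Big(\frac1\zeta\int_0^\zeta\!\dd s\,
F(y,\mu-Z_s+y)\Big),$$
and the result follows.
\end{proof}

\begin{lmm}\label{thick}
Let $K$ be a compact subset of an affine subspace $A$ of $\R^d$, thick
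relative to $A$. Then $\M$-a.e., if $\RR$ meets $K$, it meets the interior
$K^\circ$ of $K$ in $A$.
\end{lmm}

\begin{proof}
Fix a compact set $R$. Let $B$ be the set of vectors $x$ parallel to $A$
such that $R+x$ meets $K$ but not $K^\circ$. If $x\in B$ and
$z\in(R+x)\cap K$, then $x+(K^\circ-z)$ is disjoint from $B$, so $x$ is not
a density point of $B$. Thus $B$ is Lebesgue negligible. We conclude by
Fubini's theorem and translation invariance.
\end{proof}

\subsection{Some results on the equation $\Delta u=u^\alpha$}

A {\em test function} is a non-zero, nonnegative Lipschitz function with
compact support. For such an $f$ put
$$v_f(x)=\N_x\big(1-e^{-\la\mu,f\ra}\big)>0.$$
The branching of the tree at heights enters our proofs through the
following result of Dynkin \cite{Dy}. For the passage from superprocesses
to the measures $\N_x$, see \cite[Chapter 4]{DLG}.

\begin{prp}\label{dynkin}
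The function $v_f$ is $C^2$ and $\Delta v_f=v_f^\alpha-f$. If $K$ is closed
and non-empty, then $x\mapsto\N_x(\RR\cap K\neq\emptyset)$ is the maximal
nonnegative solution $u_K$ of $\Delta u=u^\alpha$ outside $K$, and
\begin{equation}\label{KO}
u_K(x)\leq C\dist(x,K)^{-2/(\alpha-1)},\qquad x\notin K,
\end{equation}
with $C$ depending only on $\alpha$ and $d$.
\end{prp}

In particular $v_f\leq u_K$ outside $K={\rm supp}\,f$, so $v_f$ tends to $0$
at infinity. Also, $u_K$ dominates every nonnegative $C^2$ function $z$
with $\Delta z\geq z^\alpha$ outside $K$. Indeed, let $\Omega$ be smooth and
relatively compact in $K^c$. The maximal solution $u_{\Omega^c}$ blows up on
$\partial\Omega$, so it dominates $z$ by the maximum principle. As
$\Omega\uparrow K^c$ it decreases to $u_K$, because $\RR$ is compact.

The following rigidity property is what allows arbitrary compact sets in
Theorem \ref{T1}.

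\begin{lmm}\label{rigid}
Let $u=u_K$. If $k$ is $C^2$ and satisfies $\Delta k=\alpha u^{\alpha-1}k$
and $0\leq k\leq u$ outside $K$, then $k=0$.
\end{lmm}

\begin{proof}
Let $A=1/(\alpha-1)$, $0<\eps<\alpha-1$ and $z=(1-A\eps^2)u+\eps k\geq0$.
Where $u>0$ we have $z=u(1+t)$ with $t=\eps k/u-A\eps^2\in[-\eps,\eps]$.
By Bernoulli's inequality,
$(1+t)^\alpha\leq(1+t)(1+(\alpha-1)t)\leq1+\alpha t+\eps^2$. Since
$\alpha A-1=A$, we get
$$z^\alpha\leq(1-A\eps^2)u^\alpha+\eps\alpha u^{\alpha-1}k=\Delta z .$$
Where $u=0$, both sides vanish. Therefore $z\leq u$, that is,
$k\leq A\eps u$. Let $\eps\downarrow0$.
\end{proof}

\section{Study of $\Lambda$}\label{study}

We proceed in four steps. We first replace the sets by soft obstacles, for
which there is an exact identity. We then obtain estimates that are uniform
in the strength of the obstacles. Next we let the obstacles harden; the
difficulty is to show that no part of the integral concentrates on them.
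The fourth step is the conformal case. Two examples close the section.

\subsection{Soft obstacles}

The function $v_f$ minimizes the action
$\int(\frac12|\nabla v|^2+\frac{1}{\alpha+1}|v|^{\alpha+1}-fv)$. The tree
diagram heuristic suggests that the minimum is a Laplace functional of the
unrooted tree. The next statement makes this precise: its right-hand side
is minus that minimum.

\begin{prp}\label{soft}
For every test function $f$,
$$\M\big(e^{-\la\mu,f\ra}-1+\la\mu,f\ra\big)
=\frac12\int fv_f+\kappa_\alpha\int v_f^{\alpha+1}<\infty.$$
\end{prp}

\begin{proof}
Write $v_t=v_{tf}$ for $t>0$. If $g$ is Lipschitz, nondecreasing, and zero
near $0$, then $g(v_t)$ has compact support, so
$$\int g'(v_t)|\nabla v_t|^2+\int v_t^\alpha g(v_t)=t\int fg(v_t).$$
Take $g(v)=1\wedge((v-\eps)_+/\eps)$, then $g(v)=(v-\eps)_+$, and let
$\eps\downarrow0$. This shows that $v_t^\alpha$ and $|\nabla v_t|^2$ are
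integrable. So is $v_t^{\alpha+1}$, as $v_t$ is bounded. Multiplying the
equation of $v_t$ by $(v_s-\eps)_+$ now gives in the limit
$\int\nabla v_s\cdot\nabla v_t=\int v_s(tf-v_t^\alpha)$. The left-hand side
is symmetric, whence
\begin{equation}\label{wronsk}
\int(v_sv_t^\alpha-v_tv_s^\alpha)=\int f\,(tv_s-sv_t).
\end{equation}
For each $x$, the map $t\mapsto v_t(x)$ is smooth, increasing, concave, and
tends to $0$ at $0$. Thus $0\leq v_t-v_s\leq(t-s)v_t/t$ for $s<t$. Divide
(\ref{wronsk}) by $t-s$ and let $s\uparrow t$. Dominated convergence gives
$$(\alpha-1)\int v_t^\alpha\,\partial_tv_t
=\int f\,(v_t-t\,\partial_tv_t)=\int f\,\big(2v_t-\partial_t(tv_t)\big).$$
Integrating over $t\in(0,1)$, we find
$$\int_0^1\dd t\int fv_t=\frac12\int fv_1+\kappa_\alpha\int v_1^{\alpha+1}.$$
By Lemma \ref{palm}, $\int fv_t=\M(Y(1-e^{-tY}))$ with $Y=\la\mu,f\ra$.
Since $\int_0^1Y(1-e^{-tY})\dd t=e^{-Y}-1+Y$, the proof is complete.
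\end{proof}

Let $f_1,\ldots,f_n$ be test functions, $n\geq2$. Put
$f_I=\sum_{i\in I}f_i$, $Y_i=\la\mu,f_i\ra$, $Y_I=\la\mu,f_I\ra$, and
$$W_f=\sum_{I\neq\emptyset}(-1)^{|I|}v_{f_I}^{\alpha+1}.$$
Apply Proposition \ref{soft} to each $f_I$, write
$\int f_Iv_{f_I}=\M(Y_I(1-e^{-Y_I}))$, and take the alternating sum. As
$\sum_I(-1)^{|I|}$ and $\sum_I(-1)^{|I|}Y_I$ both vanish when $I$ runs over
all subsets, we obtain
\begin{equation}\label{softn}
\M\Big(\prod_i(1-e^{-Y_i})\Big)
-\frac12\sum_i\M\Big(Y_ie^{-Y_i}\prod_{j\neq i}(1-e^{-Y_j})\Big)
=\kappa_\alpha\int W_f .
\end{equation}

\subsection{Finiteness and first estimates}

Fix pairwise disjoint compact sets $K_i$, and $\rho>0$ such that the
$K_i^{3\rho}$ are disjoint. We only consider families in which $f_i$ is
supported in $K_i^{\rho/2}$. Constants do not depend on the family.

Outside $\bigcup_iK_i^\rho$ there is no difficulty. On the boundary of this
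region $v_{f_I}\leq C$ by (\ref{KO}). For a fixed test function $g$ and
$C\geq1$, the function $Cv_g$ is a positive supersolution of
$\Delta u=u^\alpha$. So the maximum principle gives
\begin{equation}\label{far}
v_{f_I}\leq Cv_g\quad\mbox{outside }\bigcup_iK_i^\rho,\qquad
\mbox{where }\int v_g^{\alpha+1}<\infty .
\end{equation}
On $K_i^\rho$ we use the decomposition
\begin{equation}\label{split}
W_f=\sum_{I\neq\emptyset,\,I\not\ni i}(-1)^{|I|}v_{f_I}^{\alpha+1}
+\sum_{I\ni i}(-1)^{|I|}\big(v_{f_I}^{\alpha+1}-v_{f_i}^{\alpha+1}\big),
\end{equation}
in which the first sum is bounded by (\ref{KO}). To study the second, fix
$I\ni i$ and set
$$v=v_{f_i},\qquad h=v_{f_I}-v,\qquad \LL=-\Delta+\alpha v^{\alpha-1},$$
$$S=\{x:\rho\leq\dist(x,K_i)\leq2\rho\}.$$
Since $h(x)=\N_x(e^{-Y_i}(1-e^{-Y_{I\setminus\{i\}}}))$, we have
$0\leq h\leq C$ on $K_i^{2\rho}$. Note also that
\begin{equation}\label{two}
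0\leq v_{f_I}^{\alpha+1}-v^{\alpha+1}\leq C(v^\alpha h+h^{\alpha+1}),
\qquad \LL v=(\alpha-1)v^\alpha+f_i .
\end{equation}

\begin{lmm}\label{green}
If $k\in C^2(\R^d)$, $k\geq0$ and $\LL k\geq0$, then
$\int_{K_i^\rho}h\,\LL k\leq C\sup_Sk$.
\end{lmm}

\begin{proof}
On $K_i^{2\rho}$ we have
$\LL h=v^\alpha+\alpha v^{\alpha-1}h-(v+h)^\alpha\leq0$ by convexity. On
$S^{\rho/4}$, both $v$ and $v+h$ solve $\Delta u=u^\alpha$ and are bounded by
(\ref{KO}), so $|\nabla h|\leq C$ on $S$. Let $\chi\geq0$ be smooth, equal to
$1$ on $K_i^\rho$ and supported in $K_i^{2\rho}$. Then
$$\int\chi h\,\LL k=\int k\,\LL(\chi h)\leq
-\int_Sk\,(2\nabla\chi\cdot\nabla h+h\Delta\chi)\leq C\sup_Sk .$$
This is the claim.
\end{proof}

Taking $k=v$ shows that $\int_{K_i^\rho}(v^\alpha+f_i)h\leq C$. By
(\ref{far}), (\ref{split}) and (\ref{two}), it follows that
$\int|W_f|\leq C$. When $n=2$, the terms of the sum in (\ref{softn}) equal
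$\int f_i(v_{f_1+f_2}-v_{f_i})$ by Lemma \ref{palm}, so they are bounded too.
Take $f_i=\lambda(\rho/2-\dist(\cdot,K_i))_+$ and let $\lambda\to\infty$.
Monotone convergence yields
\begin{equation}\label{finite}
\M\big(\dist(\RR,K_1)<\rho/2,\ \dist(\RR,K_2)<\rho/2\big)<\infty .
\end{equation}

\subsection{Hard obstacles}

\noindent{\bf Proof of Theorem \ref{T1}.}
Let $f_i^m=\lambda_m(\rho/(2m)-\dist(\cdot,K_i))_+$, and mark with $m$ the
objects attached to this family. If $\RR$ avoids $K_i$, then $Y_i^m=0$ for
large $m$. If $\RR$ meets $K_i$, then $Y_i^m>0$ for every $m$. Apply the
Borel--Cantelli lemma under a probability measure equivalent to $\M$: if
$\lambda_m$ grows fast enough, then $\M$-a.e.
\begin{equation}\label{harden}
Y_i^m\to\infty\quad\mbox{on }\{\RR\cap K_i\neq\emptyset\}.
\end{equation}
The integrands on the left of (\ref{softn}) are bounded and vanish outside
the event in (\ref{finite}). So this left-hand side tends to
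$\Lambda(K_1,\ldots,K_n)$, which is finite.

For almost every $x$, (\ref{harden}) also holds $\N_x$-a.e. Dominated
convergence gives $v_{f_I^m}\to u_{K_I}$ almost everywhere outside $K_I$.
The convergence is locally uniform there, by (\ref{KO}) and interior
elliptic estimates.

Let $W$ be the integrand of (\ref{main}). By (\ref{far}), for each $r>0$,
$W_{f^m}\to W$ in $L^1$ outside $\bigcup_iK_i^r$. On $K_i^\rho$, the first
sum in (\ref{split}) converges boundedly, and on $K_i$ its limit is $W$, by
our convention that $u_K=0$ on $K$. Fatou's lemma shows that $W$ is
integrable. It therefore suffices to prove, for $I\ni i$, that
\begin{equation}\label{UI}
\lim_{r\downarrow0}\limsup_{m\to\infty}\int_{K_i^r}
\big(v_m^\alpha h_m+h_m^{\alpha+1}\big)=0 .
\end{equation}
For almost every $x\in K_i$ we have $h_m(x)\to0$ by (\ref{harden}), because
$x\in\RR$ under $\N_x$. As $h_m\leq C$ and the volume of
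$K_i^r\setminus K_i$ tends to $0$, this disposes of $h_m^{\alpha+1}$.

For the other term, let $r\leq\rho$ and let $\eta_r$ be a Lipschitz function
with $\ind_{K_i^r}\leq\eta_r\leq\ind_{K_i^{2r}}$. By (\ref{two}),
$v_m/(\alpha-1)$ is a supersolution of $\LL_mk=\eta_rv_m^\alpha$. Solve this
equation in increasing balls with zero boundary values. In the limit we
get a $C^2$ solution $k_{m,r}$ on $\R^d$ with
$0\leq k_{m,r}\leq v_m/(\alpha-1)$. By Lemma \ref{green},
$$\int_{K_i^r}v_m^\alpha h_m\leq C\sup_Sk_{m,r}.$$
If (\ref{UI}) failed, there would be $r_l\to0$ and $m_l\to\infty$ such that
$\sup_Sk_{m_l,r_l}$ stays away from $0$. On any compact subset of $K_i^c$,
these functions are uniformly bounded and eventually satisfy
$\LL_{m_l}k=0$. So a subsequence converges locally uniformly on $K_i^c$ to a
function $k$ which is not identically zero and satisfies
$$\Delta k=\alpha u_{K_i}^{\alpha-1}k,\qquad 0\leq(\alpha-1)k\leq u_{K_i}.$$
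It is $C^2$ because $u_{K_i}^{\alpha-1}$ is locally H\"older. This
contradicts Lemma \ref{rigid}. \qed

\subsection{Conformal invariance}

\noindent{\bf Proof of Theorem \ref{T2}.}
Since $u_{aK}(ax)=a^{-2/(\alpha-1)}u_K(x)$, Theorem \ref{T1} shows that
dilating the sets by $a$ multiplies $\Lambda$ by
$a^{d-2(\alpha+1)/(\alpha-1)}$. For two disjoint balls
$0<\Lambda<\infty$, so invariance forces $\alpha=(d+2)/(d-2)$.

Assume this relation. Let $\varphi$ be a M\"obius map with conformal factor
$|\varphi'|$, and put $o=\varphi^{-1}(\infty)$, $o'=\varphi(\infty)$.
Define a measure $\varphi_\#\mu$ on $\R^d\setminus\{o'\}$ by
$$\la\varphi_\#\mu,g\ra=\la\mu,f\ra,\qquad\mbox{where }
f=|\varphi'|^{(d+2)/2}\,g\circ\varphi .$$
Let $g$ be a test function whose support avoids $o'$, so that $f$ is a test
function. Put $w=|\varphi'|^{(d-2)/2}v_g\circ\varphi$. Kelvin's identity
$\Delta w=|\varphi'|^{(d+2)/2}(\Delta v_g)\circ\varphi$ gives
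$\Delta w=w^\alpha-f$ away from $o$, and $w$ tends to $0$ at infinity. Being
subharmonic near infinity and tending to $0$ there, $v_g(y)$ is
$O(|y|^{2-d})$. So if $o$ is finite, $w$ is bounded near $o$ and the
singularity is removable. By the maximum principle $w=v_f$. This means that
for $x\neq o$,
\begin{equation}\label{rooted}
\N_x(F(\varphi_\#\mu))=|\varphi'(x)|^{(d-2)/2}\,\N_{\varphi(x)}(F(\mu))
\end{equation}
whenever $F(\mu)=1-e^{-\la\mu,g\ra}$. Such functionals determine a L\'evy
measure on the non-zero Radon measures on $\R^d\setminus\{o'\}$, and $\mu$
a.e.\ gives no mass to a fixed point. Hence (\ref{rooted}) holds for every
$F\geq0$. In particular $\varphi_\#\mu$ has bounded support a.e., so
$o\notin\RR$ and this support is $\varphi(\RR)$.

The exponents $(d+2)/2$ and $(d-2)/2$ add up to that of the Jacobian. So by
Lemma \ref{palm} and (\ref{rooted}),
$$\M\big(\la\varphi_\#\mu,g\ra F(\varphi_\#\mu)\big)
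=\int|\varphi'(x)|^d g(\varphi(x))\,\N_{\varphi(x)}(F)\,\dd x
=\M\big(\la\mu,g\ra F(\mu)\big).$$
Let $g\uparrow1$ and replace $F$ by $F/\la\cdot,1\ra$. We find that
$\varphi_\#$ preserves $\M$, which proves the invariance of $\RR$.

Finally $\kappa_\alpha=1/d$, and $u_K^{\alpha+1}\dd x$ is
$(d(d-2)/4)^{d/2}$ times the volume element of $g_K$. For small $\eps$, the
function
$$\sum_{I\neq\emptyset}(-1)^{|I|}u_{K_I}^{\alpha+1}
\ind_{\{\dist(\cdot,K_I)>\eps\}}$$
equals $W$ except on the sets $K_i^\eps\setminus K_i$, where it is uniformly
bounded. Its integral thus tends to $\int W$. So the divergent terms of
(\ref{renvol}) cancel in the alternating sum, and the constant terms give
(\ref{volform}). \qed

\subsection{Two explicit cases}\label{explicit}

Let $\alpha=2$ and $T>0$. We treat together
\begin{itemize}
\item the {\em slab}: $d=1$, $K_1=[-1,0]$, $K_2=[T,T+1]$, with
$Q(y)=y^3/3$ and $\omega=1$;
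\item the {\em annulus}: $d=6$, $K_1=\{|x|\leq1\}$,
$K_2=\{e^T\leq|x|\leq2e^T\}$, with $Q(y)=2y^2+y^3/3$ and $\omega=\pi^3$.
\end{itemize}
Write $u(t)=y(t)$ in the first case and $u(x)=|x|^{-2}y(\log|x|)$ in the
second. The equation becomes $y''=Q'(y)$, and $u^3\dd x$ becomes
$\omega y^3\dd t$. The function $y_1$ attached to $K_1$ blows up at $0$ and
satisfies $y_1'^2=2Q(y_1)$ on $(0,\infty)$. The function $y_{12}$ attached
to $K_1\cup K_2$ blows up at $0$ and $T$. Between them it satisfies
$y_{12}'^2=2(Q(y_{12})-Q(m))$, where its minimum $m$ is determined by
$$T=\sqrt2\int_m^\infty\frac{\dd y}{\sqrt{Q(y)-Q(m)}}.$$
By the symmetry $t\mapsto T-t$, formula (\ref{main}) reads
$$\Lambda=\frac\omega3\lim_{\eps\downarrow0}
\Big(\int_\eps^{T/2}y_{12}^3\,\dd t-\int_\eps^\infty y_1^3\,\dd t\Big).$$
The two first order equations give $y_1(\eps)\sim6\eps^{-2}$ and
$y_{12}(\eps)-y_1(\eps)=O(\eps^4)$. So when $y$ is taken as the variable,
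the two upper limits may be identified with an error $O(\eps)$, and
$$\Lambda=\frac{\omega\sqrt2}{6}\int_0^\infty y^3
\bigg(\frac{\ind_{\{y>m\}}}{\sqrt{Q(y)-Q(m)}}-\frac1{\sqrt{Q(y)}}\bigg)
\dd y .$$
By Theorem \ref{T2} and the connectedness of $\RR$, this gives the crossing
mass of any two disjoint spheres in $\R^6$.

For the slab, let $B=\int_1^\infty(y^3-1)^{-1/2}\dd y
=\Gamma(1/3)^3/(2^{4/3}\pi)$. Then $T=B\sqrt{6/m}$. Differentiating
$y\sqrt{y^3-1}$ shows that $\Lambda=\sqrt6Bm^{5/2}/15=\frac{72}5B^6T^{-5}$.
(Related one-dimensional computations are due to Delmas \cite{De}.) By
Theorem \ref{T3}(i), the number of critical clusters that join two
coordinate hyperplanes at distance $L$ is, per unit area, asymptotic to
$$\frac{9\,\Gamma(1/3)^{18}}{160\,\pi^6}\;\theta\,L^{-5}.$$

\section{Large-scale asymptotics for percolation}\label{perco}

From now on $\alpha=2$. Let $\CC(x)$ be the cluster of $x$,
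$B_n=[-n,n]^D$, and $\CC_n$ the cluster of $0$ for the percolation
restricted to $B_n$. We use the following known results, valid for
$D\geq11$.
\begin{itemize}
\item[(A)] $P(x\leftrightarrow y)\leq C(1+|x-y|)^{2-D}$ \cite{Ha,FH}.
\item[(B)] $P(0\leftrightarrow\partial B_n)\leq Cn^{-2}$ \cite{KN}.
\item[(C)] For $\beta>3D/2$ there is $c>0$ such that
$P(|\CC_n|\leq\lambda n^4\mid0\leftrightarrow\partial B_n)\leq
\exp(-c\lambda^{-1/3})$ for large $n$ and all
$\lambda>(\log n)^\beta n^{-3}$ \cite[Theorem 4]{CHS}.
\item[(D)] There are $a,b>0$ such that $L^2$ times the law of
$L^{-4}\sum_{y\in\CC(0)}\delta_{y/L}$ converges to $a\N_0(b\mu\in\cdot)$,
weakly after restriction to the measures of total mass greater than
$\eps$, for every $\eps>0$ \cite[Theorem 1.1]{CCFK}.
\end{itemize}
In (D) the tree is embedded in $\R^D$, and $a,b$ absorb the normalization of
\cite{CCFK}. Projecting this tree gives the tree embedded in $\R^d$. We set
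$\theta=a/b$.

The discrete counterpart of $\theta\M$ is the measure on clusters
$$M_L(F)=L^{6-d}\sum_{x\in\Z^d}E\big[F(\CC(x))/|\CC(x)|\big].$$
If $\HH$ is the set of clusters whose shadow meets every $K_i$, then
$M_L(\HH)=L^{6-d}E[X_L]$. For $G\geq0$ invariant under translation of both
arguments by $\{0\}\times\Z^{D-d}$, we have the analog of Lemma \ref{palm}:
\begin{equation}\label{MT}
M_L\Big(\sum_{y\in\CC}G(y,\CC)\Big)=L^{6-d}\sum_{y\in\Z^d}E[G(y,\CC(y))].
\end{equation}
To see this, translate the term indexed by $(x,y)$ so as to bring $y$ into
$\Z^d$. Then $x$ ranges over $\Z^D$, and the sum over $x$ cancels the factor
$1/|\CC|$.

Statement (D) only sees mass, whereas a crossing could be made by a cluster
with almost none. Moreover $M_L$ gives more weight to small clusters. The
next lemma, proved in Sect.~\ref{thin}, deals with both points. It plays for
$M_L$ the role of the lower mass bound of \cite{CCFK}.

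Let $K\subset\R^d$ be compact and $0<\eps<r$. Let $\DD(K,r)$ be the set of
clusters whose shadow meets $K$ and has diameter at least $r$. Let
$\CC^\eps(z)$ be the set of vertices joined to $z$ by an open path whose
projection stays within distance $\eps L$ of $\pi z$. A cluster
$\CC\in\DD(K,r)$ is {\em $\delta$-thin} if $|\CC^\eps(z)|\leq\delta L^4$ for
some $z\in\CC$ with $\pi z\in LK$.

\begin{lmm}\label{thinlemma}
There are $C$ and $L_0$, depending only on $D,K,r,\eps$, such that for
$L\geq L_0$, $0<\delta\leq1$ and $R\geq r$,
$$M_L(\delta\mbox{-thin})\leq C\delta,\qquad M_L(\DD(K,R))\leq C/R .$$
\end{lmm}

In this section we apply it with $K=\bigcup_iK_i$ and $r$ the distance
between two disjoint sets of the family, so that $\HH\subset\DD(K,r)$.

\medskip
\noindent{\bf Proof of Theorem \ref{T3}(i).}
Let $\nu_\CC=L^{-4}\sum_{y\in\CC}\delta_{\pi y/L}$. Take test functions
$\phi_1,\ldots,\phi_n$ on $\R^d$, let $\gamma(t)=1\wedge(2t-1)_+$, and put
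$$\Psi_\delta(\nu)=\prod_i\gamma\big(\la\nu,\phi_i\ra/\delta\big),\qquad
F(\nu)=\Psi_\delta(\nu)/\la\nu,\phi_1\ra,$$
with $0/0=0$. The function $F$ is bounded and continuous, and vanishes on
measures of small total mass. By (\ref{MT}),
$$M_L(\Psi_\delta(\nu_\CC))=L^{-d}\sum_{y\in\Z^d}\phi_1(y/L)\,
L^2E[F(\nu_{\CC(y)})].$$
By (D) and the continuity of translations, $L^2E[F(\nu_{\CC(y)})]$ is
uniformly bounded, and tends to $a\N_x(F(b\mu))$ when $y/L\to x$. Dominated
convergence and Lemma \ref{palm} give
\begin{equation}\label{conv}
M_L(\Psi_\delta(\nu_\CC))\longrightarrow
a\int\phi_1(x)\,\N_x(F(b\mu))\,\dd x=\theta\,\M(\Psi_\delta(b\mu)).
\end{equation}

First choose $\ind_{K_i^\eps}\leq\phi_i\leq\ind_{K_i^{2\eps}}$. A cluster of
$\HH$ which is not $\delta$-thin has $\Psi_\delta(\nu_\CC)=1$. So
$$\limsup_{L\to\infty} M_L(\HH)\leq
\theta\Lambda(K_1^{2\eps},\ldots,K_n^{2\eps})+C\delta.$$
Let $\delta\downarrow0$, then $\eps\downarrow0$. By (\ref{finite}) and the
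compactness of $\RR$, we get $\limsup M_L(\HH)\leq\theta\Lambda$. This part
does not use thickness.

Next choose $\phi_i=\dist(\cdot,K_i^c)$. Then
$\Psi_\delta(\nu_\CC)\leq\ind_\HH(\CC)$. As $\delta\downarrow0$,
$\Psi_\delta(b\mu)$ increases to the indicator that $\RR$ meets the
interior of every $K_i$. So (\ref{conv}) and Lemma \ref{thick} give
$\liminf M_L(\HH)\geq\theta\Lambda$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{T3}(ii) and (iii).}
Let $d\geq6$. The argument only uses the conclusion of (i), so it also
applies to $A_\pm$ once (i) has been proved for them in Sect.~\ref{thin}.

Given the configuration, $X_L$ is a sum of independent Bernoulli variables
with parameters $q_\CC=|\CC\cap\Z^d|/|\CC|$, $\CC\in\HH$. The sum of the
parameters, and a truncation of it, are
$$U_L=\sum_{x\in\Z^d}\frac{\ind_\HH(\CC(x))}{|\CC(x)|},\qquad
U'_L=\sum_{x\in\Z^d,\,|x|\leq RL}
\frac{\ind_\HH(\CC(x))}{|\CC(x)|\vee\delta L^4}.$$
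Let $q'_\CC\leq q_\CC$ be the contribution of $\CC$ to $U'_L$. For large $R$,
the two differ only if $\CC$ is $\delta$-thin or belongs to $\DD(K,R/2)$.
Lemma \ref{thinlemma}, with $\eps=r/2$, thus gives
\begin{equation}\label{trunc}
L^{6-d}E[U_L-U'_L]\leq C(\delta+1/R).
\end{equation}

The summand of $U'_L$ is the difference of the functions
$$\frac{\ind_\HH(\CC)}{\delta L^4}\qquad\mbox{and}\qquad
\ind_\HH(\CC)\Big(\frac1{\delta L^4}-\frac1{|\CC|\vee\delta L^4}\Big).$$
Both are nondecreasing in the vertex set of $\CC$, with values in
$[0,(\delta L^4)^{-1}]$. For such a function $F$ we use the classical
repulsion of distinct clusters. Given $\CC(x)=A\not\ni y$, the cluster of
$y$ is that of percolation on $\Z^D\setminus A$, which is stochastically
smaller than an unconditioned cluster. Hence
$${\rm Cov}\big(F(\CC(x)),F(\CC(y))\big)\leq
(\delta L^4)^{-2}P(x\leftrightarrow y).$$
It follows that ${\rm Var}(U'_L)\leq4\Sigma_L$, where
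$$\Sigma_L=(\delta L^4)^{-2}\sum_{x,y\in\Z^d,\ |x|,|y|\leq RL}
P(x\leftrightarrow y).$$
Fix $\delta$ and $R$. By (A), $\Sigma_L=O(L^{d-6})$ if $d=D$, and
$\Sigma_L=O(L^{d-7})$ if $d<D$. In all cases $\Sigma_L=o(L^{2(d-6)})$.
Together with (\ref{trunc}) and (i), this shows that
\begin{equation}\label{LLN}
L^{6-d}U_L\longrightarrow\theta\Lambda\quad\mbox{in mean}.
\end{equation}
Since $E[(X_L-U_L)^2]\leq E[U_L]=O(L^{d-6})$, statement (ii) follows.

Now let $d=6$. We have $q_\CC^2\leq2q_\CC'^2+2(q_\CC-q'_\CC)$ and
$E[\sum_\CC q_\CC'^2]\leq\Sigma_L$. So (\ref{trunc}) gives
$E[\sum_\CC q_\CC^2]\to0$. By (\ref{LLN}) and the Poisson approximation of
Bernoulli sums, $X_L$ is asymptotically Poisson with mean $\theta\Lambda$.

For several families, let $\HH_1,\ldots,\HH_k$ be the corresponding sets of
clusters. Any intersection of them is again a set of this form. By
inclusion--exclusion, the analog of (\ref{LLN}) holds for each atom of the
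partition they induce on $\bigcup_j\HH_j$. Given the configuration, the
counts in distinct atoms are independent. They therefore converge to
independent Poisson variables with the means prescribed by $\theta\M$, which
is (iii). \qed

\section{Some results on thin clusters}\label{thin}

It remains to prove Lemma \ref{thinlemma} and to treat the faces. From (B)
and (C) we deduce that for all $n\geq1$ and $\lambda>0$,
\begin{equation}\label{tail}
P\big(0\leftrightarrow\partial B_n,\ |\CC_n|\leq\lambda n^4\big)
\leq C\lambda^2n^{-2}.
\end{equation}
Indeed, the event is empty for $\lambda<n^{-4}$, so we may assume $n$ large.
If $\lambda\geq\lambda_n:=2(\log n)^\beta n^{-3}$, the bound is immediate.
If $n^{-4}\leq\lambda<\lambda_n$, use (C) at $\lambda_n$, where it gives
$O(n^{-8})$.

\medskip
\noindent{\bf Proof of Lemma \ref{thinlemma}.}
One exceptional vertex is too little for (\ref{MT}) to be useful, so we look
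for a scale at which there are many. Put
$$\eps_j=2^{-j}\eps,\qquad\delta_j=2^{-11j}\delta,\qquad
n_j=\lfloor\eps_{j+1}L/\sqrt d\rfloor.$$
We only use indices with $2^j\leq L^{4/11}$. For these,
$n_j\geq\eps_{j+1}L/(2\sqrt d)$ once $L\geq L_0$. Call a vertex $y$
{\em $j$-bad} if $\pi y\in LK^\eps$, if $y$ is connected to
$y+\partial B_{n_j}$, and if its cluster within $y+B_{n_j}$ has at most
$\delta_jL^4$ vertices.

Let $\CC$ be $\delta$-thin, with witness $z$. Let $j\geq0$ be the first index
such that $|\CC^{\eps_{j+1}}(z)|>\delta_{j+1}L^4$; it exists because these
sets contain $z$. Then $1\leq|\CC^{\eps_j}(z)|\leq\delta_jL^4$, so
$2^j\leq L^{4/11}$. Let $y\in\CC^{\eps_{j+1}}(z)$. The cluster of $y$ within
$y+B_{n_j}$ is contained in $\CC^{\eps_j}(z)$. The projection of this box
has diameter at most $\eps L<rL$, so $\CC$ leaves the box. Hence $y$ is
$j$-bad, and $\CC$ has more than $\delta_{j+1}L^4$ vertices that are $j$-bad.
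By (\ref{MT}) and (\ref{tail}),
$$M_L(\delta\mbox{-thin})\leq\sum_j\frac{L^{6-d}}{\delta_{j+1}L^4}\cdot
CL^d\cdot\frac1{n_j^2}\Big(\frac{\delta_jL^4}{n_j^4}\Big)^2
\leq C\sum_j2^{10j}\delta_j\leq C\delta .$$

A cluster of $\DD(K,R)$ which is not $\delta$-thin has more than
$\delta L^4$ vertices above $LK^\eps$. Each of them is connected to distance
at least $RL/2$. By (\ref{MT}) and (B),
$M_L(\DD(K,R))\leq C\delta+C/(\delta R^2)$. Take $\delta=r/R$. \qed

\medskip
\noindent{\bf End of the proof of Theorem \ref{T3}.}
Let $d=D$, and let $\HH$ be the set of clusters that meet $LA_-$ and
$LA_+$. The upper bound in (i) was proved for all compact sets, so we need
only show that $\liminf M_L(\HH)\geq\theta\Lambda(A_-,A_+)$.

Fix $\eta\in(0,1/4)$, and for $0\leq\eps<1/4$ put
$$A_\pm(\eta,\eps)=[\pm1-\eps,\pm1+\eps]\times[-1+\eta,1-\eta]^{D-1}.$$
These sets are thick when $\eps>0$. For $k\in\Z$, let $\EE_k$ be the set of
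clusters of diameter at least $L$ that meet
$[k-\eps L,k+\eps L]\times[-(1-\eta)L,(1-\eta)L]^{D-1}$ but not
$\{k\}\times[-L,L]^{D-1}$. Its measure does not depend on $k$. So by (i)
for thick sets,
\begin{equation}\label{faces}
\liminf M_L(\HH)\geq\theta\Lambda(A_-(\eta,0),A_+(\eta,0))
-2\limsup M_L(\EE_0).
\end{equation}
We bound $M_L(\EE_0)$ by averaging over $0\leq k<L$. For these $k$ we have
$\EE_k\subset\DD(K,1)$, where $K=[-2,2]^D$. Below, constants may depend on
$\eta$.

Let $s\in(0,1)$. Call $\CC\in\DD(K,1)$ {\em good} if, for every
$z\in\CC\cap LK$, the first coordinates of the vertices of $\CC^\eta(z)$ span
an interval of length at least $sL$. Let $J$ be the set of integers $l$ such
that $\CC$ meets $\{l\}\times[-L,L]^{D-1}$. If a good cluster belongs to
$\EE_k$, then $k\notin J$, and $k$ is within $\eps L$ of a maximal interval
of $J$ of length at least $sL$. At most $C/s$ such intervals come within
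$\eps L$ of $[0,L]$. So a good cluster belongs to at most $C\eps L/s$ of the
sets $\EE_k$, $0\leq k<L$.

A cluster of $\DD(K,1)$ which is not good is either $\delta$-thin (with
radius $\eta$), or contains at least $\delta^2L^8$ pairs
$x,y\in B_{3L}$ with $|x_1-y_1|\leq sL$. By (A), the integral under $M_L$ of
the number of such pairs is at most $CL^{6-D}\cdot L^D\cdot(sL+1)L$. With
Lemma \ref{thinlemma} we conclude that
$$\limsup_{L\to\infty}M_L(\EE_0)\leq C\Big(\frac\eps s+\delta
+\frac s{\delta^2}\Big).$$
Take $\delta=\eps^{1/4}$ and $s=\eps^{3/4}$, and let $\eps\downarrow0$. The
last term of (\ref{faces}) disappears. Finally
$\Lambda(A_-(\eta,0),A_+(\eta,0))\uparrow\Lambda(A_-,A_+)$ as
$\eta\downarrow0$, by Lemma \ref{thick} applied in the two hyperplanes. \qed

\medskip
\noindent{\bf A closing comment.}
Theorem \ref{T3}(iii) concerns six-dimensional shadows of percolation in
higher dimension. It says nothing about percolation on $\Z^6$ itself, where
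logarithmic corrections are expected. We conjecture that there the number
of clusters joining $LK_1$ to $LK_2$, divided by a slowly varying function of
$L$, converges to $V(K_1\cup K_2)-V(K_1)-V(K_2)$ for disjoint smooth sets.

\end{document}
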